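\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\loc}{\mathrm{loc}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\title{Singular Value Estimates and the Reconstruction\\ of a Magnetic Field with Square Integrable Potential}
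\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We reconstruct the magnetic field of a Schr\"odinger operator in $\R^n$, $n\ge3$, from its Cauchy data on a Lipschitz boundary. The magnetic potential may be any real $L^2$ field plus a complex $L^n$ field, and the electric potential any nonnegative $L^1$ function plus a complex $L^{n/2}$ function. The electric potential is reconstructed as well, as soon as one of the exponents $2$ and $1$ is increased. No smallness or continuity is assumed. Both quantities are given by regularized traces of a scattering operator, which is found from a boundary integral equation.
\end{abstract}

\section{Introduction}

Let $\Omega\subseteq\R^n$, $n\ge3$, be a bounded open set with Lipschitz boundary, and put $D=-i\nabla$. This paper concerns the operator
\[
H_{W,q}=(D+W)^2+q .
\]
Coefficients on $\Omega$ are always extended by zero, and $\curl W$ is taken in $\R^n$. We call a compactly supported pair $(W,q)$ \emph{admissible} if
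\begin{equation}\label{adm}
A:=\re W\in L^2,\qquad F:=\im W\in L^n,\qquad q=V+q',\quad 0\le V\in L^1,\quad q'\in L^{n/2}.
\end{equation}
Here $q'$ may be complex. These are the natural exponents for the form
\[
Q(u,v)=\int_\Omega (D+W)u\cdot\overline{(D+\overline W)v}+qu\bar v\,dx .
\]
Below $2$ and $1$ the form need not be finite on test functions. Below $n$ and $n/2$ its real part need not be bounded from below.

Let $\cH(\Omega)$ consist of all $u\in L^2(\Omega)$ with $(D+A)u,\,|q|^{1/2}u\in L^2(\Omega)$. Such a function lies in $W^{1,1}(\Omega)$, so it has a trace $f$. If $H_{W,q}u=0$ weakly in $\Omega$, then $\langle\psi,\bar v\rangle=Q(u,v)$, $v\in C^\infty(\overline\Omega)$, defines the Neumann data $\psi=\partial_\nu u+i(W\cdot\nu)u$. The measurements are the set $C_{W,q}$ of all these pairs $(f,\psi)$. If $W\in L^n$, $q\in L^{n/2}$, and $0$ is not a Dirichlet eigenvalue, then $C_{W,q}$ is the graph of the usual Dirichlet to Neumann map $\Lambda_{W,q}:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$. Because of gauge invariance, the goal is to compute $\curl W$ and $q$ from $C_{W,q}$.

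For $W=0$, uniqueness is due to Sylvester and Uhlmann \cite{SU}, and reconstruction to Nachman \cite{Na} and Novikov \cite{No}. With a magnetic field, uniqueness was proved by Sun \cite{Sun} for small fields and by Nakamura, Sun and Uhlmann \cite{NSU} for smooth ones; see also Eskin and Ralston \cite{ER}. Krupchyk and Uhlmann \cite{KU} reached $W,q\in L^\infty$. For $n=3$, Haberman \cite{Ha} treated $W$ small in $W^{s,3}$, $s>0$, and $q\in W^{-1,3}$.

Reconstruction has required more. Salo \cite{Sa} computed $\curl W$ on simply connected $C^{1,1}$ domains, for $q\in L^\infty$ and $W$ continuous with bounded divergence and zero boundary values. To compute $q$ he assumed also $W\in C^{1+\varepsilon}$ and $\partial\Omega\in C^{2+\varepsilon}$. Campos \cite{Cam} considered a cylindrical setting, and Caro, Garc\'ia-Ferrero and Rogers \cite{CGR} reconstructed Lipschitz conductivities. We know of no earlier procedure for unbounded magnetic potentials.

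The closest work in method is that of Chen, Jiang, Liu and Tao \cite{CJLT1,CJLT2} on uniqueness for $W^{1,n}$ and $W^{1,2}$ conductivities. They superpose complex geometrical optics (CGO) solutions with a common real weight of size $\tau$, discard $o(\tau^{n-2})$ of them, and read off a Fourier transform from a trace. We take over these three ideas. Three further difficulties arise here. A large magnetic potential is not a small perturbation on any subspace of codimension $o(\tau^{n-2})$. The form domain is not $H^1$. Finally, a reconstruction formula may not refer to the discarded subspace, which is unknown.

We fix some notation. Let $B$ be a ball whose interior contains the supports of the coefficients. Fix $\theta\in S^{n-1}$, let $\tau$ be large, and put
\[
\Sigma=S^{n-1}\cap\theta^\perp,\qquad \mu=\omega-i\theta\ \ (\omega\in\Sigma),\qquad N=\tau^{n-2},\qquad D_\tau=D-i\tau\theta .
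\]
The operator $P=D_\tau^2$ has symbol $P(\xi)=|\xi|^2-\tau^2-2i\tau\theta\cdot\xi$. The Faddeev operator $G$ is the Fourier multiplier $1/P(\xi)$, applied to compactly supported distributions. We write $\hat h(\xi)=\int e^{-ix\cdot\xi}h\,dx$ and, for $g\in L^2(\Sigma)$,
\[
Eg(x)=N^{1/2}\int_\Sigma e^{i\tau\omega\cdot x}g(\omega)\,d\omega,\qquad E^*h(\omega)=N^{1/2}\hat h(\tau\omega).
\]
Let $\cH=\cH(\R^n)$. An unmarked norm is an $L^2$ norm or an operator norm.

\begin{definition}
A \emph{CGO solution with density $g$} is a function $u\in\cH_\loc$ such that
\[
H_{W,q}(e^{\tau\theta\cdot x}u)=0\ \text{ in }\R^n,\qquad u=Eg-Gh,\quad\text{where } h=-Pu .
\]
The first equation makes $h$ compactly supported. The \emph{response} of $u$ is $E^*h$. Let $\cE$ be the space of densities for which a CGO solution exists. The \emph{scattering operator} $T_{W,q}$ maps $g\in\cE$ to its response of least norm, and vanishes on $\cE^\perp$.
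\end{definition}

We will see that $T_{W,q}$ is a well defined bounded operator on $L^2(\Sigma)$ for large $\tau$. The first theorem replaces the unique solvability used in \cite{Na,Sa}.

\begin{thm}\label{thm1}
Let $(W,q)$ be admissible. As $\tau\to\infty$, the codimension of $\cE$ and the dimension of the space of CGO solutions with density $0$ are $o(N)$. For each $\eta>0$ and all large $\tau$, every $g$ in some subspace of codimension at most $\eta N$ has a CGO solution with
\[
\norm{u}_{L^2(B)}\le C\norm g ,
\]
where $C$ depends only on $n$, $B$, $\eta$ and $\norm W_{L^2}$.
\end{thm}

For $a\in C(\Sigma)$ and $\varphi\in\mathscr S(\R^n)$, let $M$ be the operator on $L^2(\Sigma)$ with kernel $M(\omega,\omega')=Na(\omega)\varphi(\tau(\omega'-\omega))$. For a family $Y=Y_\tau$ of bounded operators, put $Y^{(\varepsilon)}=Y(I+\varepsilon^2Y^*Y)^{-1}$. We write $\Tr_{a,\varphi}(Y)=c$ if
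\[
\lim_{\varepsilon\to0}\ \limsup_{\tau\to\infty}\ \bigl|N^{-1}\tr(MY^{(\varepsilon)})-c\bigr|=0 .
\]
Our main result is the following.

\begin{thm}\label{thm2}
Let $(W,q)$ be admissible and vanish outside $\Omega$. For every $\theta$, the operator $T_{W,q}$ is obtained from $C_{W,q}$ by solving the boundary integral equation \eqref{BE}.
\begin{enumerate}
\item[(a)] For all $a$ and $\varphi$,
\begin{equation}\label{formW}
\Tr_{a,\varphi}(\tau^{-1}T_{W,q})=2\int_\Sigma\int_{\{\theta,\omega\}^\perp}a(\omega)\varphi(\xi)\,\mu\cdot\widehat W(\xi)\,d\xi\,d\omega .
\end{equation}
Thus $\curl W$ can be reconstructed from $C_{W,q}$.
\item[(b)] Assume in addition that $\re W\in L^r$ and $q\in L^p$, where $r\ge2$, $p\ge1$ and $(r,p)\ne(2,1)$. Let $\widetilde W$ be the potential computed from $\curl W$ in \eqref{Wtilde}, and let $q_0=|\im\widetilde W|^2$. Then
\begin{equation}\label{formq}
\Tr_{a,\varphi}(T_{W,q}-T_{\widetilde W,q_0})=\int_\Sigma\int_{\{\theta,\omega\}^\perp}a(\omega)\varphi(\xi)\,(\hat q-\hat q_0)(\xi)\,d\xi\,d\omega .
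\end{equation}
Thus $q$ can be reconstructed from $C_{W,q}$.
\end{enumerate}
\end{thm}

In particular, both $\curl W$ and $q$ are reconstructed for all complex $W\in L^n$ and $q\in L^{n/2}$, which is the scale invariant class. There is no condition on the boundary values of $W$, on the spectrum, or on the topology of $\Omega$. Part (a) covers the whole admissible class. Part (b) misses one pair of exponents: we do not know whether $q$ is determined when $\re W$ is only in $L^2$ and $q$ is only in $L^1$. We also do not treat distributional $q$ as in \cite{Ha}.

The procedure has four steps.
\begin{enumerate}
\item Solve \eqref{BE}, and compute $T_{W,q}$ from \eqref{resp}.
\item Compute $\curl W$ from \eqref{formW}.
\item Form $\widetilde W$ and $q_0$, and compute $T_{\widetilde W,q_0}$ by solving the direct problem.
\item Compute $q$ from \eqref{formq}.
\end{enumerate}

Section 2 sets up a calculus of operators modulo small rank, and Section 3 gives estimates for the free operator. Theorem \ref{thm1} is proved in Section 4. There the large magnetic term is handled by a determinant estimate, which turns Salo's solvability theorem for regular potentials into a bound involving only $\norm W_{L^2}$. Section 5 treats the boundary integral equation and gauge invariance. The two parts of Theorem \ref{thm2} are proved in Sections 6 and 7.

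\section{Operators modulo small rank}

For a bounded operator $Y$ between Hilbert spaces, let $s_j(Y)$ be its distance to the operators of rank less than $j$. Equivalently, $s_j(Y)$ is the infimum of the norms of $Y$ on closed subspaces of codimension less than $j$. We write $\norm Y_{HS}$ and $\norm Y_{\tr}$ for the Hilbert--Schmidt and trace norms. Standard facts about these are in \cite{GK}.

All operators and norms below may depend on $\tau$. The next notion is an asymptotic version of the generalized singular values in \cite{FK}.

\begin{definition}
For $\eta>0$ let $[Y]_\eta=\limsup_{\tau\to\infty}s_{\lceil\eta N\rceil}(Y)$. We call $Y$ \emph{tame} if $[Y]_\eta<\infty$ for all $\eta$, and \emph{negligible} if $[Y]_\eta=0$ for all $\eta$. We write $Y\simeq Z$ if $Y-Z$ is negligible, and $Y\equiv Z$ if $Y-Z$ has rank $o(N)$.
\end{definition}

For tame families,
\[
[Y+Z]_{\eta+\eta'}\le[Y]_\eta+[Z]_{\eta'},\qquad [YZ]_{\eta+\eta'}\le[Y]_\eta[Z]_{\eta'},\qquad [Y^*]_\eta=[Y]_\eta .
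\]
So the product of a tame and a negligible family is negligible. An inequality $\norm{Yg}\le\norm{Z_1g}+\norm{Z_2g}$ gives $[Y]_{2\eta}\le[Z_1]_\eta+[Z_2]_\eta$. The relation $\equiv$ is preserved under multiplication by arbitrary operators.

\begin{lemma}\label{HS}
Suppose that $\norm{Yg}_{L^\infty}\le CN^{1/2}\norm g$, and let $\rho\in L^2$. Then $[\rho Y]_\eta\le C\eta^{-1/2}\norm\rho$. If also $Y$ tends to $0$ in norm as a map into $L^2$, then $\rho Y$ is negligible.
\end{lemma}

\begin{proof}
For an orthonormal sequence $(e_j)$ we have $\sum|Ye_j(x)|^2\le C^2N$ almost everywhere. Hence $\norm{\rho Y}_{HS}\le CN^{1/2}\norm\rho$, and $s_j\le j^{-1/2}\norm{\cdot}_{HS}$ gives the first claim. For the second, approximate $\rho$ in $L^2$ by bounded functions.
\end{proof}

The following lemma is a variant of Carleman's determinant bound for resolvents. It contains no smallness assumption on $\norm K$.

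\begin{lemma}\label{det}
Let $K$ have spectral radius at most $1/2$, and let $s_j(K)\le(m/j)^{1/2}$ for all $j$. Then $s_j((I+K)^{-1})\le Ce^{Cm/j}$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Put $Y=K^3$. Then $s_i(Y)\le(3m/i)^{3/2}$, so $\prod_i(1+s_i(Y))\le e^{Cm}$. By Weyl's inequality, the eigenvalues of $K$ in decreasing order of modulus satisfy $|\lambda_i|\le\min\{1/2,(em/i)^{1/2}\}$. Therefore
\[
|\det(I+Y)|\ge\exp\Bigl(-2\sum|\lambda_i|^3\Bigr)\ge e^{-Cm}.
\]
We also have
\[
|\det(I+Y)|\prod_{i\le j}s_i((I+Y)^{-1})\le\prod_i(1+s_i(Y)).
\]
Indeed, in a finite dimension $k\ge j$ the left side equals $\prod_{i\le k-j}s_i(I+Y)$, and the general case follows by approximation in trace norm. Thus $s_j((I+Y)^{-1})\le e^{Cm/j}$. Finally, $(I+K)^{-1}=(I-K+K^2)(I+Y)^{-1}$ and $s_j(I-K+K^2)\le C(1+m/j)$.
\end{proof}

\section{Estimates for the free operator}

Let $\delta(\xi)=\operatorname{dist}(\xi,\tau\Sigma)$ and $d=1+\delta$. Writing $\xi=\xi_1\theta+\xi'$ with $\xi'\perp\theta$, we have
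\begin{equation}\label{symbol}
|P(\xi)|=\delta(\xi)\bigl(\xi_1^2+(|\xi'|+\tau)^2\bigr)^{1/2},\qquad |\{d\le\lambda\}|\le C\lambda^2(\tau+\lambda)^{n-2}.
\end{equation}
The operator $L=P+4\tau^2$ is elliptic, with $|L(\xi)|\sim\tau^2+|\xi|^2$.

We use a modification of the spaces of Haberman and Tataru \cite{HT}. For $0\le b\le1$, let $X^b$ be $H^2(\R^n)$ with the norm
\[
\norm f_{X^b}=\norm{w_b(D)f},\qquad w_b=d^{\,b}(1+d/\tau)^{2-b}.
\]
Duals are taken with respect to the $L^2$ inner product. Since $w_b(\xi+\xi_*)\le w_b(\xi)(1+|\xi_*|)^2$, multiplication by a test function is bounded on $X^b$ uniformly in $\tau$.

For $\kappa\ge2$ let $\Pi_\kappa$ be the Fourier projection to $|\xi|\le\kappa\tau$, and let $\Pi=\Pi_2$. On $|\xi|\ge2\tau$ we have $w_b\sim\tau^{b-2}|\xi|^2$. This and \eqref{symbol} give
\begin{gather}
\norm{Lf}\sim\tau^2\norm f_{X^0},\qquad
\kappa^2\norm{(1-\Pi_\kappa)f}+\norm{(1-\Pi_\kappa)f}_{X^0}\le C\tau^{-b}\norm f_{X^b},\label{high}\\
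\norm{\Pi_\kappa f}_{L^\infty}\le C_{\kappa,b}N^{1/2}\tau^{1-b}\norm f_{X^b}\qquad(b<1).\label{sup}
\end{gather}
Fix a real $\chi\in C_c^\infty$ equal to $1$ near $\overline B$, and put $\Gamma=\chi(G-L^{-1})\chi$. The next lemma is a form of the localization estimate in \cite{HT}.

\begin{lemma}\label{loc}
For $0\le b\le1$, the maps $\chi E:L^2(\Sigma)\to X^b$ and $\tau\Gamma:(X^{1-b})^*\to X^b$ are bounded uniformly in $\tau$. Moreover,
\begin{equation}\label{near}
\int_{\delta\le1}|\widehat{\chi h}|^2\,\delta^{-1}d\xi\le C\norm h_{(X^b)^*}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma$ be a positive measure on $\{\delta\le1\}$ which gives uniformly bounded mass to unit balls. Then $\int|\hat\chi(\xi-\xi_*)|\,d\sigma(\xi)\le Cd(\xi_*)^{-4}$. By Cauchy--Schwarz and $w_b\le4d^2$,
\[
\int|\widehat{\chi h}|^2d\sigma\le C\int|\hat\chi|*|\hat h|^2\,d\sigma\le C\norm h^2_{(X^b)^*}.
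\]
Surface measure on $\tau\Sigma$ gives the bound for $\chi E$ by duality. The measure $\delta^{-1}d\xi$ gives \eqref{near}, since $\tau\Sigma$ has codimension two. The symbol of $\tau(G-L^{-1})$ is $4\tau^3/(PL)$, which is at most $C\delta^{-1}(1+d/\tau)^{-3}$ in modulus. On $\delta\ge1$ this is at most $C(w_bw_{1-b})^{-1}$. On $\delta\le1$ we apply \eqref{near} to both sides of the pairing.
\end{proof}

The principal part of the magnetic perturbation will be
\[
\cM_W=\tau^{-1}\Pi(D_\tau\cdot W+W\cdot D_\tau)\Pi .
\]

\begin{lemma}\label{free}
\begin{enumerate}
\item[(a)] If $\rho\in L^2$ and $0\le b<1$, then $\tau^{b-1}\rho\Pi_\kappa:X^b\to L^2$ is negligible.
\item[(b)] If $0<b<1$, then $s_j(\rho\Pi:X^b\to L^2)\le C(N/j)^{b/2}\norm\rho_{L^{2/b}}$.
\item[(c)] If $0<b<1$, then $s_j(\cM_W:X^b\to(X^{1-b})^*)\le C(N/j)^{1/2}\norm W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{sup} and Lemma \ref{HS}. Cwikel's theorem \cite{Cw} states that
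\[
s_j(\rho(x)k(D))\le C_sj^{-1/s}\norm\rho_{L^s}\norm k_{L^{s,\infty}},\qquad 2<s<\infty .
\]
For $k=w_b^{-1}1_{|\xi|\le2\tau}$ and $s=2/b$, \eqref{symbol} gives $\norm k_{L^{s,\infty}}^s\le CN$. This proves (b). For (c), note that $\tau^{-1}D_\tau$ is bounded on the range of $\Pi$. Factor each component as $W_k=|W_k|^{1-b}(\operatorname{sgn}W_k)|W_k|^b$, and apply (b) with $1-b$ and $b$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Write $e^{-\tau\theta\cdot x}H_{W,q}e^{\tau\theta\cdot x}=P+\cV$, so that
\[
\cV=D_\tau\cdot W+W\cdot D_\tau+W^2+q .
\]
A prime on an operator will denote the same operator for the adjoint problem, in which $(W,q,\theta)$ is replaced by $(\overline W,\bar q,-\theta)$. The spaces $\cH$, $X^b$ and the operator $E$ are the same for both problems.

\medskip
\noindent\emph{Step 1: Removing the high frequencies.}
We give $\cH$ the norm
\[
\norm u_\cH^2=\norm{(D+A)u}^2+\norm{|q|^{1/2}u}^2+\tau^2\norm u^2 .
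\]
We use the following known facts for real $A\in L^2$ and $q\in L^1$ \cite{Si,LS}. The space $C_c^\infty$ is dense in $\cH$. One has $|\nabla|u||\le|(D+A)u|$. The operator $H_A$ associated with the form $\norm{(D+A)u}^2$ satisfies $|e^{-tH_A}u|\le e^{t\Delta}|u|$.

By the Sobolev inequality, any function in $L^{n/2}$ is form bounded with respect to $H_A$ with arbitrarily small relative bound. This applies to $|F|^2$ and to $|q|-\re q\le2|q'|$. Hence for large $\tau$ we have $\norm{Fu}\le\norm u_\cH$ and
\[
\re((L+\cV)u,u)=\norm{(D+A)u}^2-\norm{(F-\tau\theta)u}^2+\int(\re q+4\tau^2)|u|^2\ge\tfrac12\norm u_\cH^2 .
\]
So $R=(L+\cV)^{-1}:\cH^*\to\cH$ exists and has norm at most $2$. Define
\[
J=RL:H^2\to\cH,\qquad \cT=L(I-J):H^2\to H^{-2}.
\]
The identity $(L+\cV)J=L$ gives $\cT=\cV J$. Thus $\cT f$ is supported in $B$. Since $\cT^*=\cT'$, it follows that $\cT=\chi\cT\chi$.

If $f$ has compact spectrum, then $f\in\cH$. Writing $\cV=(D_\tau+W)\cdot W+W\cdot D_\tau+q$, we obtain
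\begin{equation}\label{Vbound}
\norm{\cV f}_{\cH^*}\le C\bigl(\norm{\rho f}+\tau^{-1}\norm{\rho D_\tau f}\bigr),\qquad \rho=|W|+|q|^{1/2}\in L^2 .
\end{equation}
By Lemma \ref{free}(a), $\tau^{b-1}\cV\Pi_\kappa:X^b\to\cH^*$ is negligible for $0\le b<1$. We also have the identities
\begin{align}
J-\Pi_\kappa&=-R\cV\Pi_\kappa+R(1-\Pi_\kappa)L,\label{Jid}\\
\Pi_\kappa\cT&=\Pi_\kappa\cV\Pi_\kappa+(\cV'\Pi_\kappa)^*(J-\Pi_\kappa).\label{Tid}
\end{align}

\begin{lemma}\label{Jlem}
Let $0\le b<1$. Then $[\tau^{b-1}(J-\Pi_\kappa):X^b\to\cH]_\eta\le C/\kappa$, with $C$ independent of $\kappa$ and $\eta$. Consequently:
\begin{enumerate}
\item[(a)] $I-J:X^0\to L^2$ is negligible.
\item[(b)] $\tau^{b-1}\rho J:X^b\to L^2$ is negligible whenever $\rho\in L^2$ and $\norm{\rho u}\le C\norm u_\cH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\in\cH$, $t=(\kappa\tau)^{-2}$ and $v=e^{-tH_A}u$. The spectral theorem gives $\tau\norm{u-v}\le\kappa^{-1}\norm u_\cH$ and $\norm{(D+A)v}\le\norm u_\cH$. Since $\tau\norm{(1-\Pi_\kappa)v}\le\kappa^{-1}\norm{Dv}$, we get
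\[
\tau\norm{(1-\Pi_\kappa)u}\le2\kappa^{-1}\norm u_\cH+\kappa^{-1}\norm{Av}.
\]
Now $\norm v_{L^\infty}\le C_\kappa N^{1/2}\norm u_\cH$ and $\norm v\le\tau^{-1}\norm u_\cH$. By Lemma \ref{HS}, the map $u\mapsto Av$ is negligible. Taking adjoints, we obtain $[\tau(1-\Pi_\kappa):L^2\to\cH^*]_\eta\le2/\kappa$.

The first term in \eqref{Jid} is negligible after multiplication by $\tau^{b-1}$. For the second we use the last estimate together with $\norm{(1-\Pi_\kappa)Lf}\le C\tau^{2-b}\norm f_{X^b}$. This proves the first claim. Parts (a) and (b) follow from \eqref{high} and Lemma \ref{free}(a) by letting $\kappa\to\infty$.
\end{proof}

\begin{lemma}\label{lin}
For $0<b<1$ one has $\tau^{-1}\cT\simeq\cM_W$ as maps $X^b\to(X^{1-b})^*$.
\end{lemma}

\begin{proof}
By \eqref{high}, the map $L(1-\Pi_\kappa):L^2\to(X^{1-b})^*$ has norm at most $C\tau^{1+b}$. Write $I-J=(1-\Pi_\kappa)-(J-\Pi_\kappa)$. Then \eqref{high} and Lemma \ref{Jlem} give $[\tau^{-1}(1-\Pi_\kappa)\cT]_\eta\le C/\kappa$.

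Next multiply \eqref{Tid} by $\tau^{-1}=\tau^{-b}\tau^{b-1}$. The last term is negligible, because $\tau^{-b}\cV'\Pi_\kappa$ is negligible on $X^{1-b}$. The term $\tau^{-1}\Pi_\kappa(W^2+q)\Pi_\kappa$ is negligible by Lemma \ref{free}(a), applied on both sides. In the first order terms we may replace each $\Pi_\kappa$ by $\Pi$ with negligible error. Indeed, $\Pi_\kappa-\Pi$ has norm $O(\tau^{-b})$ from $X^b$ to $L^2$, while $\tau^{-b}W\Pi_\kappa$ is negligible on $X^{1-b}$; the same holds with $b$ and $1-b$ interchanged. Thus $[\tau^{-1}\cT-\cM_W]_\eta\le C/\kappa$ for every $\kappa$.
\end{proof}

\noindent\emph{Step 2: Smooth potentials.}
Fix $0<b<1$, and consider on $X^b$ the operators
\[
K=\Gamma\cT,\qquad K_W=\tau\Gamma\cM_W .
\]
The second is linear in $W$. By Lemmas \ref{loc}, \ref{free} and \ref{lin},
\begin{equation}\label{KW}
K\simeq K_W,\qquad s_j(K_W)\le C(N/j)^{1/2}\norm W .
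\end{equation}

We use Salo's estimate \cite[Theorem 1.1]{Sa} in the following form. Let $W\in C_c^\infty(B)$ be complex, let $q=0$, and let $\tau\ge\tau_0(W)$. Then $(P+\cV)u=y$ has a unique solution with $\langle x\rangle^{-1/2}u\in H^1$ whenever $\langle x\rangle^{1/2}y\in L^2$, and
\begin{equation}\label{Salo}
\tau\norm{\langle x\rangle^{-1/2}u}+\norm{\langle x\rangle^{-1/2}Du}\le C_W\norm{\langle x\rangle^{1/2}y}.
\end{equation}
For $W=0$ the solution is $Gy$. This is the statement in \cite{Sa} with $\zeta=\tau\mu$, conjugated by $e^{i\tau\omega\cdot x}$.

\begin{lemma}\label{smooth}
If $W\in C_c^\infty(B)$ and $\norm W\le m$, then $I+K_W$ is invertible for large $\tau$, and $[(I+K_W)^{-1}]_\eta\le C(\eta,m)$.
\end{lemma}

\begin{proof}
Take $q=0$. For $h\in L^2(B)$, the function $u=Gh$ solves $(P+\cV)u=(I+\cV G)h$. Hence \eqref{Salo} gives $\norm h\le C_W\norm{(I+\cV G)h}$. As $\cV G$ is compact on $L^2(B)$, the inverse of $I+\cV G$ is bounded uniformly in $\tau$. The same is true of $I+\cV\Gamma$, since $\norm{\cV L^{-1}}=O(\tau^{-1})$. The maps $\tau^{-1}\cV:X^b\to L^2(B)$ and $\tau\Gamma:L^2(B)\to X^b$ are uniformly bounded. So
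\[
(I+\Gamma\cV)^{-1}=I-\Gamma(I+\cV\Gamma)^{-1}\cV
\]
is uniformly bounded on $X^b$. By \eqref{high} and its dual, $\tau^{-1}\cV-\cM_W$ tends to $0$ in norm as a map $X^b\to(X^{1-b})^*$. Therefore $K_W$ and $(I+K_W)^{-1}$ are uniformly bounded for large $\tau$, with bounds depending on $W$.

Apply this to $z_0W$, where $z_0\in\mathbf C$. For large $\tau$, the operator $I+zK_W$ is then invertible for $z$ in a disc about $z_0$ which does not depend on $\tau$. Finitely many such discs cover $|z|\le2$. Thus $K_W$ has spectral radius at most $1/2$ for large $\tau$. Now \eqref{KW} and Lemma \ref{det} give a bound which depends on $W$ only through $m$.
\end{proof}

\noindent\emph{Step 3: Admissible potentials.}

\begin{prop}\label{inv}
Let $(W,q)$ be admissible with $\norm W\le m$. For large $\tau$, the operator $I+K$ is Fredholm of index zero, and its kernel has dimension $o(N)$. Its Moore--Penrose inverse $Z$ on $X^b$ satisfies
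\[
Z(I+K)\equiv I\equiv(I+K)Z,\qquad [Z]_\eta\le C(\eta,m).
\]
\end{prop}

\begin{proof}
By \eqref{KW}, $K$ is the sum of a compact operator and one of small norm. This gives the Fredholm property. Fix $\eta$. By \eqref{KW} and Lemma \ref{smooth}, we can choose $W_1\in C_c^\infty(B)$ with $\norm{W_1}\le m+1$ so close to $W$ that $Z_1=(I+K_{W_1})^{-1}$ satisfies $[Z_1(K-K_{W_1})]_\eta<1/2$. We have
\[
f=Z_1(I+K)f-Z_1(K-K_{W_1})f .
\]
Hence $\norm f_{X^b}\le C(\eta,m)\norm{(I+K)f}_{X^b}$ on a closed subspace of codimension at most $2\eta N$. The kernel therefore has dimension at most $2\eta N$. The image of this subspace has the same codimension as the subspace, and $Z$ is bounded by $C(\eta,m)$ on it. Since $\eta$ is arbitrary, the claims follow.
\end{proof}

\noindent\emph{Step 4: The integral equation.}

\begin{lemma}\label{IElem}
CGO solutions $u$ with density $g$ correspond bijectively to solutions $f\in H^2$ of
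\begin{equation}\label{IE}
(I+K)f=\chi Eg .
\end{equation}
Under this correspondence $h=\cT f$, and $u=Jf$ near $\overline B$.
\end{lemma}

\begin{proof}
Let $f$ solve \eqref{IE}. Put $h=\cT f$, $u=Eg-Gh$ and $\tilde f=u+L^{-1}h$. Then $\tilde f\in H^2_\loc$, and \eqref{IE} says that $f=\chi\tilde f$. Since $Jf=f-L^{-1}h$, we get $u=Jf+(1-\chi)\tilde f\in\cH_\loc$. Also $\cV u=\cV Jf=h=-Pu$. So $u$ is a CGO solution.

Conversely, let $u$ be a CGO solution. Then $h=\cV u\in H^{-2}$ is supported in $B$. Put
\[
\tilde f=u+L^{-1}h=Eg-(G-L^{-1})h\in H^2_\loc,\qquad f=\chi\tilde f,\qquad v=f-L^{-1}h .
\]
The function $v$ equals $u$ near $\overline B$. Away from $\overline B$, the function $L^{-1}h$ is smooth and decays exponentially together with its derivatives. Hence $v\in\cH$, and $(L+\cV)v=Lf-h+\cV u=Lf$. Thus $v=Jf$ and $\cT f=h$, and \eqref{IE} follows.
\end{proof}

By Proposition \ref{inv}, the space $\cE$ is closed and has codimension $o(N)$. The responses of a given density form an affine space of dimension $o(N)$. In particular $T_{W,q}$ is well defined and bounded. Fix a bounded linear map $\cS=\cS_{W,q}$ which assigns a solution of \eqref{IE} to each $g\in\cE$ and vanishes on $\cE^\perp$. For every $b\in(0,1)$ we have
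\begin{equation}\label{Sid}
(I+K)\cS\equiv\chi E,\qquad \cS\equiv Z\chi E,\qquad T_{W,q}\equiv(\chi E)^*\cT\cS .
\end{equation}
So $\cS$ is tame into each of these spaces $X^b$, with bounds depending on the coefficients only through $\norm W$. Since $\norm{Jf}\le C\norm f_{X^0}$, Theorem \ref{thm1} follows. \qed

\medskip
We note a continuity property. For two admissible pairs, \eqref{Sid} and \eqref{KW} give $\cS_1-\cS_2\simeq Z_1(K_{W_2}-K_{W_1})Z_2\chi E$. Using also Lemma \ref{lin}, we obtain, for $\norm{W_1},\norm{W_2}\le m$,
\begin{equation}\label{cont}
[\cS_{W_1,q_1}-\cS_{W_2,q_2}]_\eta+[\tau^{-1}(T_{W_1,q_1}-T_{W_2,q_2})]_\eta\le C(\eta,m)\norm{W_1-W_2}.
\end{equation}

\section{Equivalent problems}

Let $G_\tau=e^{\tau\theta\cdot x}\mathscr F^{-1}(1/P)$. This is a fundamental solution of $-\Delta$, and it defines the single layer potential $S_\tau\psi=G_\tau*(\psi\,dS)$. The boundary integral equation is that of Nachman \cite{Na,Na2}, written for Cauchy data:
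\begin{equation}\label{BE}
f+S_\tau(\psi-\Lambda_{0,0}f)=e^{\tau\theta\cdot x}Eg\ \text{ on }\partial\Omega,\qquad
(f,\psi)\in C_{W,q}\cap(H^{1/2}\times H^{-1/2}).
\end{equation}

\begin{prop}\label{BEprop}
Let $(W,q)$ be admissible and vanish outside $\Omega$. The solutions of \eqref{BE} are exactly the Cauchy data of the functions $e^{\tau\theta\cdot x}u$, where $u$ is a CGO solution with density $g$. The response of $u$ is
\begin{equation}\label{resp}
\omega\mapsto N^{1/2}\langle\psi-\Lambda_{0,0}f,\ e^{-i\tau\mu\cdot x}\rangle .
\end{equation}
\end{prop}

\begin{proof}
Put $v=e^{\tau\theta\cdot x}u$ and $v_0=e^{\tau\theta\cdot x}Eg$. A global solution is a CGO solution precisely when
\begin{equation}\label{rad}
v=v_0-G_\tau*\Delta v ,
\end{equation}
and its response is $N^{1/2}\langle\Delta v,e^{-i\tau\mu\cdot x}\rangle$. Neither \eqref{rad} nor the response is affected if we add a compactly supported distribution to $v$.

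Let $u$ be a CGO solution. Then $v\in W^{1,1}_\loc$, and outside $\overline\Omega$ it is harmonic and locally $H^1$ up to the boundary. Hence its Cauchy data $(f,\psi)$ equal its exterior trace and normal derivative, which lie in $H^{1/2}\times H^{-1/2}$. Let $\tilde v$ be equal to $v$ outside $\Omega$ and to the harmonic extension of $f$ inside. Then $\Delta\tilde v=(\psi-\Lambda_{0,0}f)\,dS$, and $\tilde v$ satisfies \eqref{rad}. This gives \eqref{BE} and \eqref{resp}.

Conversely, let $(f,\psi)$ solve \eqref{BE}, and put $\tilde v=v_0-S_\tau(\psi-\Lambda_{0,0}f)\in H^1_\loc$. This function satisfies \eqref{rad}, is harmonic off $\partial\Omega$, and has trace $f$. Its interior normal derivative is $\Lambda_{0,0}f$, so its exterior one is $\psi$. Replace $\tilde v$ in $\Omega$ by a solution with Cauchy data $(f,\psi)$. The result is a global solution in $\cH_\loc$ which satisfies \eqref{rad}.
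\end{proof}

Thus $T_{W,q}$ is computed from $C_{W,q}$. We also need gauge invariance for gauges which may be unbounded.

\begin{lemma}\label{gauge}
Let $(W,q)$ be admissible. Let $\Phi$ be supported in $B$, with $\re\Phi\in H^1$ and $\im\Phi\in W^{1,n}$. Then $T_{W-\nabla\Phi,q}=T_{W,q}$.
\end{lemma}

\begin{proof}
It is enough to show that $v\mapsto e^{i\Phi}v$ takes global solutions of finite local energy for $(W,q)$ to such solutions for $(W-\nabla\Phi,q)$. Indeed, this changes $v$ only on a compact set, and the inverse map has the same form. For real $\Phi$ the claim follows from the product rule. It remains to treat $e^{i\Phi}=e^s$ with $s\in W^{1,n}$ real.

Let $s_k$ be the truncation of $s$ to $[-k,k]$. Multiplication by $e^{s_k}$ is bounded on $\cH$, and $v_k=\chi e^{s_k}v$ solves
\[
H_{W+i\nabla s_k,q}\,v_k=-[\Delta,\chi]v\in L^2 .
\]
In this proof we use the norm of $\cH$ with $\tau=1$. Since $|\nabla s_k|\le|\nabla s|$, the form bounds in Section 4 are uniform in $k$. They give $\norm{v_k}_\cH\le C(\norm{v_k}+1)$. By the Sobolev inequality, for any $t>0$,
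\[
\norm{v_k}\le e^t\norm{\chi v}+C|\{s>t\}|^{1/n}\norm{v_k}_\cH .
\]
Taking $t$ large shows that $(v_k)$ is bounded in $\cH$. It therefore converges weakly to $\chi e^sv$. Since $\nabla s_k\to\nabla s$ in $L^n$, we may pass to the limit in the equation.
\end{proof}

\section{Reconstruction of the magnetic field}

We will use the following limit. If $\Psi(\xi,\omega,\omega')$ is continuous and $O(\langle\xi\rangle^{-n})$, then rescaling $\omega'$ about $\omega$ and applying dominated convergence gives
\begin{equation}\label{scale}
N\int_\Sigma\int_\Sigma\Psi(\tau(\omega'-\omega),\omega,\omega')\,d\omega'd\omega\ \longrightarrow\ \int_\Sigma\int_{\{\theta,\omega\}^\perp}\Psi(\xi,\omega,\omega)\,d\xi\,d\omega .
\end{equation}
For $h\in L^1(B)$, the operator $E^*hE$ has kernel $N\hat h(\tau(\omega'-\omega))$, where $\omega$ is the input variable. Factoring $h$ through $|h|^{1/2}$, and using Lemma \ref{loc}, we get
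\begin{equation}\label{born}
\norm{E^*hE}_{\tr}\le CN\norm h_{L^1},\qquad \norm{E^*hE}\le C\norm h_{L^\infty}.
\end{equation}
Define $\cB_W=2\sum_kE^*W_kE\mu_k$, where $\mu_k$ acts on $L^2(\Sigma)$ by multiplication.

We recall the asymptotics for $W\in C_c^\infty(B)$ and $q=0$. By \eqref{Salo}, the CGO solution with density $g$ is then unique. It equals $N^{1/2}\int u_\omega\,g(\omega)\,d\omega$, where $u_\omega=e^{i\tau\omega\cdot x}-G\cV u_\omega$. Put
\[
\phi_\omega(x)=-\frac1{2\pi}\int_{\R^2}\frac{\mu\cdot W(x-y_1\omega+y_2\theta)}{y_1+iy_2}\,dy .
\]
By \cite[Lemma 6.1]{Sa}, uniformly in $\omega$,
\begin{equation}\label{amp}
u_\omega=e^{i\tau\omega\cdot x}(e^{i\phi_\omega}+r_\omega),\qquad \norm{r_\omega}_{L^2(B)}+\tau^{-1}\norm{Dr_\omega}_{L^2(B)}\to0 .
\end{equation}
We also use the identity of Eskin and Ralston \cite{ER}, in the form given in \cite[Lemma 6.2]{Sa}:
\begin{equation}\label{ERid}
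\int e^{-ix\cdot\xi}(e^{i\phi_\omega}-1)\,\mu\cdot W\,dx=0\qquad\text{for }\xi\perp\theta,\omega .
\end{equation}
The proofs of these two lemmas do not use the assumption on Dirichlet eigenvalues made in \cite{Sa}.

\begin{prop}\label{magn}
For every admissible pair, $\tau^{-1}T_{W,q}\simeq\cB_W$.
\end{prop}

\begin{proof}
By \eqref{born}, $[\cB_W]_\eta\le C\eta^{-1}\norm W_{L^1}$. In view of \eqref{cont}, we may therefore assume that $W\in C_c^\infty(B)$ and $q=0$. By \eqref{amp},
\[
\tau^{-1}\cV u_\omega=e^{i\tau\omega\cdot x}\bigl(2e^{i\phi_\omega}\mu\cdot W+o(1)\bigr)\qquad\text{in }L^2(B).
\]
After superposition, the error is an operator into $L^2(B)$ with Hilbert--Schmidt norm $o(N^{1/2})$. It is thus negligible, and $E^*$ is bounded on $L^2(B)$. Up to a negligible term, $\tau^{-1}T_{W,0}-\cB_W$ therefore has kernel
\[
2N\bigl((e^{i\phi_\omega}-1)\,\mu\cdot W\bigr)^{\wedge}(\tau(\omega'-\omega)).
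\]
Its Hilbert--Schmidt norm is $o(N^{1/2})$ by \eqref{scale} and \eqref{ERid}.
\end{proof}

A negligible operator may have a huge trace. The regularization $Y^{(\varepsilon)}$ removes this difficulty, without any knowledge of the exceptional subspace.

\begin{lemma}\label{trace}
Let $\cB=\sum_kE^*h_kEc_k$ be a finite sum, with $h_k\in L^1(B)$ and $c_k\in C(\Sigma)$. If $Y\simeq\cB$, then
\[
\Tr_{a,\varphi}(Y)=\sum_k\int_\Sigma\int_{\{\theta,\omega\}^\perp}a(\omega)c_k(\omega)\varphi(\xi)\hat h_k(\xi)\,d\xi\,d\omega .
\]
\end{lemma}

\begin{proof}
Schur's test gives $\norm M\le C$. Moreover $M=aE^*hE$ with $\hat h(\xi)=\varphi(-\xi)$, so $\norm M_{\tr}\le CN$.

Let $\mathbf Y=\bigl(\begin{smallmatrix}0&Y\\ Y^*&0\end{smallmatrix}\bigr)$, which is self-adjoint. Then $\varepsilon Y^{(\varepsilon)}$ is the upper right block of $(\varepsilon\mathbf Y-i)^{-1}$. Hence $\norm{Y^{(\varepsilon)}}\le\varepsilon^{-1}$. The resolvent identity shows that the map $Y\mapsto Y^{(\varepsilon)}$ preserves $\simeq$, and that it is $2$-Lipschitz in trace norm. Thus $Y_1=Y^{(\varepsilon)}-\cB^{(\varepsilon)}$ is negligible and has norm at most $2/\varepsilon$. For any $\eta$,
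\[
|\tr(MY_1)|\le\eta N\norm M\norm{Y_1}+\norm M_{\tr}\,s_{\lceil\eta N\rceil}(Y_1).
\]
So $\tr(MY_1)=o(N)$ for each fixed $\varepsilon$.

If the $h_k$ are bounded, then $\norm{\cB^{(\varepsilon)}-\cB}_{\tr}\le\varepsilon^2\norm\cB^2\norm\cB_{\tr}\le C\varepsilon^2N$. For general $h_k$, approximation in $L^1$, the bound \eqref{born} and the Lipschitz property give
\[
\sup_\tau N^{-1}\norm{\cB^{(\varepsilon)}-\cB}_{\tr}\to0\qquad\text{as }\varepsilon\to0 .
\]
Finally, \eqref{scale} gives the limit of $N^{-1}\tr(M\cB)$.
\end{proof}

Proposition \ref{magn} and Lemma \ref{trace} prove \eqref{formW}. Since $\widehat W$ is continuous, letting first $a$ and then $\varphi$ concentrate gives $(\omega-i\theta)\cdot\widehat W(\xi)$ whenever $\xi\perp\theta,\omega$. Adding the values for $\theta$ and $-\theta$ gives $\omega\cdot\widehat W(\xi)$ for every unit vector $\omega\perp\xi$. A suitable $\theta$ exists because $n\ge3$. Hence we have found all the functions $\xi_j\widehat W_k-\xi_k\widehat W_j$, and Theorem \ref{thm2}(a) is proved.

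\section{Reconstruction of the electric potential}

Assume the hypotheses of Theorem \ref{thm2}(b). Decreasing the exponents, we may suppose that one of the following holds:
\[
\text{(i)}\ \ r=2,\ \ 1<p\le n/2;\qquad\qquad\text{(ii)}\ \ 2<r\le n,\ \ p=1 .
\]

We first choose a gauge. Write $W=W^c+\nabla\Phi$ with $\Phi=\Delta^{-1}\dv W$. The field $W^c$ is known, since
\[
\widehat W^c_k=|\xi|^{-2}\sum_j\xi_j(\xi_j\widehat W_k-\xi_k\widehat W_j).
\]
Let $B_0\supseteq\overline\Omega$ be a ball centered at the origin, and take $B\supseteq\overline{B_0}$. Outside $B_0$ the function $\Phi$ is harmonic, and it tends to $0$ at infinity. There $\Phi(x)=\int_1^\infty x\cdot W^c(tx)\,dt$ is known. Choose a real $\chi_0\in C_c^\infty(B)$ equal to $1$ near $\overline{B_0}$, and set
\begin{equation}\label{Wtilde}
\widetilde W=W^c+\nabla((1-\chi_0)\Phi)=W-\nabla(\chi_0\Phi).
\end{equation}
The first expression is computed from $\curl W$. The second shows that $\widetilde W$ is supported in $B$. By the Calder\'on--Zygmund inequality, $\re\widetilde W\in L^r$ and $\im\widetilde W\in L^n$. Also $\dv\widetilde W\in C_c^\infty$, and $T_{\widetilde W,q}=T_{W,q}$ by Lemma \ref{gauge}.

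From now on we write $W=A+iF$ for $\widetilde W$. Operators for the known pair $(W,q_0)$, where $q_0=|F|^2$, carry the subscript $0$. Those for $(W,q)$ have no subscript. The reason for this choice of $q_0$ is the following estimate.

\begin{lemma}\label{mean}
For large $\tau$, CGO solutions for $(W,q_0)$ and for the adjoint problem satisfy
\[
\norm u_{L^\infty(B(x,1/2\tau))}\le C\tau^{n/2}\norm u_{L^2(B(x,1/\tau))},\qquad x\in B .
\]
\end{lemma}

\begin{proof}
Put $v=e^{\tau\theta\cdot x}u$ and $\nabla_A=\nabla+iA$. The terms containing $|F|^2$ cancel, and the equation reads
\[
\int\nabla_Av\cdot\overline{\nabla_A\varphi}+2F\cdot\nabla_Av\,\bar\varphi-F\cdot\nabla(v\bar\varphi)\,dx=0 .
\]
Take $\varphi=\beta v/v_\varepsilon$, where $0\le\beta\in C_c^\infty$ and $v_\varepsilon=(|v|^2+\varepsilon^2)^{1/2}$. We have $\re(\bar v\nabla_Av)=v_\varepsilon\nabla v_\varepsilon$ and $|\nabla v_\varepsilon|\le|\nabla_Av|$. Taking real parts and letting $\varepsilon\to0$, we find that $|v|\in H^1_\loc$ satisfies
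\[
-\Delta|v|+2F\cdot\nabla|v|+(\dv F)|v|\le0 .
\]
Nonnegative subsolutions of an equation with drift in $L^n$ and bounded zero order coefficient obey the stated estimate on all small balls \cite[\S5]{St}. (In Moser's iteration the drift is absorbed uniformly in the exponent, because its $L^n$ norm on small balls is small.) The weight $e^{\tau\theta\cdot x}$ varies by a bounded factor on balls of radius $1/\tau$. For the adjoint problem, replace $F$ and $\theta$ by $-F$ and $-\theta$.
\end{proof}

Let $U=J_0\cS_0$ and $U'=J_0'\cS_0'$. Near $\overline B$, the functions $Ug$ and $U'g$ are CGO solutions. In particular they are bounded on $B$. The next estimate is the only place where the condition $(r,p)\ne(2,1)$ is used.

\begin{prop}\label{weight}
For $\rho\in L^{2p}(B)$ one has $[\rho U]_\eta+[\rho U']_\eta\le C_\eta\norm\rho_{L^{2p}}$.
\end{prop}

In case (ii) we need a lemma which excludes focusing of the scattered waves.

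\begin{lemma}\label{focus}
Let $w\in L^r(B)$ with $r>2$. For dyadic $\lambda$ with $2\le\lambda\le\tau$, let $m_\lambda$ be supported in $\{\delta\le\lambda\}$ and satisfy $|\partial^\gamma m_\lambda|\le C_\gamma\lambda^{-1-|\gamma|}$. Then for every $\eta>0$,
\[
\sum_\lambda\norm{m_\lambda(D)(w\Pi f)}_{L^\infty}\le C_\eta N^{1/2}\norm f_{X^1}
\]
for all $f$ in a subspace of codimension at most $\eta N$.
\end{lemma}

\begin{proof}
Let $\alpha=1/(4n)$, $c=\min\{\alpha/8,(r-2)/16\}$ and $b=2/r$. Fix $\lambda$. Let $\Pi^\flat$ be the Fourier projection to $\{d\le\lambda^c\}$, and let $\Pi^\sharp$ be the projection to $\{\delta\le\lambda\}$. Choose $\beta\in C_c^\infty$ equal to $1$ on the unit ball, and split $w=w_1+w_2+w_3$, where
\[
w_1=w1_{|w|>\lambda^{1/4}},\qquad w_3=\beta(D/\lambda^{1+\alpha})(w-w_1).
\]
We estimate four operators on $X^1$.

First, Lemma \ref{free}(b) gives $s_j(w(\Pi-\Pi^\flat))\le C(N/j)^{1/r}\lambda^{-c(1-b)}$.

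Second, $\norm{w_1}\le C\lambda^{-(r-2)/8}$. By \eqref{symbol},
\[
\norm{w_1\Pi^\flat}_{HS}\le CN^{1/2}\lambda^{c-(r-2)/8}\le CN^{1/2}\lambda^{-c}.
\]

Third,
\[
\norm{\Pi^\sharp w_2\Pi^\flat}_{HS}^2\le C\int|\hat w_2(\xi_*)|^2\,\bigl|\{\xi:d(\xi)\le\lambda^c,\ \delta(\xi+\xi_*)\le\lambda\}\bigr|\,d\xi_* ,
\]
and $|\xi_*|\ge\lambda^{1+\alpha}$ on the support of $\hat w_2$. Let $\xi$ lie in the set above, and let $\tau\omega$ be its nearest point in $\tau\Sigma$. Then $\delta(\tau\omega+\xi_*)\le2\lambda$, so
\[
|\theta\cdot\xi_*|\le2\lambda,\qquad \bigl|\omega\cdot\xi_*+|\xi_*|^2/2\tau\bigr|\le4\lambda .
\]
These conditions confine $\omega$ to a slab of width $C\lambda^{-\alpha}$ in $\theta^\perp$. Such a slab meets $\Sigma$ in measure at most $C\lambda^{-\alpha/2}$. Hence $\norm{\Pi^\sharp w_2\Pi^\flat}_{HS}^2\le CN\lambda^{2c-\alpha/2}\le CN\lambda^{-2c}$.

It follows that $Y_\lambda=\Pi^\sharp(w\Pi-w_3\Pi^\flat)$ satisfies
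\[
s_j(Y_\lambda)\le C\lambda^{-c_0}\max\{1,N/j\}^{1/2},\qquad c_0=c(1-b).
\]
For $\eta\le1$, it therefore has norm at most $C\eta^{-1/2}\lambda^{-c_0/2}$ on a subspace of codimension at most $\eta\lambda^{-c_0}N$. Both quantities are summable in $\lambda$. Since $\norm{m_\lambda}_{L^2}\le CN^{1/2}$, the map $m_\lambda(D):L^2\to L^\infty$ has norm at most $CN^{1/2}$. So the terms $m_\lambda(D)Y_\lambda f$ obey the required bound.

Fourth, consider the symbol $\xi_*\mapsto m_\lambda(\xi+\xi_*)\beta(\xi_*/\lambda^{1+\alpha})$ for fixed $\xi$. Its inverse Fourier transform is bounded by $C\lambda^{n+n\alpha-1}\langle\lambda x\rangle^{-n-1}$, and so has $L^1$ norm at most $C\lambda^{-3/4}$. Thus $\norm{m_\lambda(\xi+D)w_3}_{L^\infty}\le C\lambda^{-1/2}$. Expanding $\Pi^\flat f$ in plane waves, we get
\[
\norm{m_\lambda(D)(w_3\Pi^\flat f)}_{L^\infty}\le C\lambda^{-1/2}\norm{\widehat{\Pi^\flat f}}_{L^1}\le CN^{1/2}\lambda^{c-1/2}\norm f .
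\]
This is also summable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weight}]
The two operators are treated in the same way, so we consider $U$. In this proof all operators and spaces refer to $(W,q_0)$, and we drop the subscript. Let $g\in\cE$, $f=\cS g$ and $u=Jf$. For $y$ depending linearly on $g$, the notation $\norm y\lesssim c_\tau$ will mean the following: for each $\eta$ and large $\tau$, one has $\norm y\le C_\eta c_\tau\norm g$ on a subspace of codimension at most $\eta N$. Recall that $\norm f_{X^b}\lesssim1$ for $0<b<1$.

\smallskip
\emph{Case} (i). Take $b=1/p$ and normalize $\norm\rho_{L^{2p}}=1$. Write $u=\Pi f+z$. By Lemma \ref{free}(b), $\norm{\rho\Pi f}\lesssim1$. By Lemma \ref{Jlem}, $\norm z\lesssim\tau^{-b}$. Lemma \ref{mean} and \eqref{sup} then give
\[
\norm z_{L^\infty(B)}\le C\bigl(\norm{\Pi f}_{L^\infty}+\tau^{n/2}\norm z\bigr)\lesssim N^{1/2}\tau^{1-b}.
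\]
Split $\rho=\rho_1+\rho_2$ with $\rho_2=\rho1_{|\rho|>\tau^b}$. Then $\norm{\rho_1z}\lesssim1$. Also $\norm{\rho_2}\le\tau^{b(1-p)}=\tau^{b-1}$, so the Hilbert--Schmidt bound in the proof of Lemma \ref{HS} gives $\norm{\rho_2z}\lesssim1$.

\smallskip
\emph{Case} (ii). By Lemma \ref{HS} it suffices to prove $\norm u_{L^\infty(B)}\lesssim N^{1/2}$. Take $b=2/r$. Since $W$ and $q_0^{1/2}$ lie in $L^r$, Lemma \ref{free}(b) and \eqref{Vbound} show that $\cV\Pi$ and $\cV'\Pi$ are tame from $X^b$ to $\cH^*$.

We first improve the bound on $f$. Put
\[
y=(I-J)f=R\cV\Pi f+(I-J)(1-\Pi)f .
\]
Since $f=\chi Eg-\Gamma Ly$, Lemma \ref{loc} with $b=1$ gives $\norm f_{X^1}\le C\norm g+C\tau\norm y$. For any $\varepsilon,\eta>0$, Lemma \ref{Jlem}(a) and \eqref{high} give
\[
\tau\norm y\le2\norm{\cV\Pi f}_{\cH^*}+\varepsilon\norm f_{X^1}
\]
on a subspace of codimension at most $\eta N$. Absorbing the last term and using \eqref{Jid}, we obtain
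\[
\norm f_{X^1}\lesssim1,\qquad \norm y\lesssim\tau^{-1},\qquad \norm{(J-\Pi)f}_\cH\lesssim1 .
\]
Let $h=\cT f=Ly$. Then $\norm h_{(X^0)^*}\lesssim\tau$. By \eqref{Tid}, $\Pi h=\tau\cM_Wf+e$, where
\[
e=\Pi(W^2+q_0)\Pi f+(\cV'\Pi)^*(J-\Pi)f .
\]
Here $\norm e_{(X^b)^*}\lesssim1$ and $e=\Pi e$, so $\norm e\lesssim\tau^b$.

Near $\overline B$ we have $u=Eg-Gh$, and $\norm{Eg}_{L^\infty}\le CN^{1/2}\norm g$. Choose $\beta\in C_c^\infty(\mathbf C)$ supported in $|z|\le1$ and equal to $1$ for $|z|\le1/2$. Put $\beta_\lambda=\beta(P(\xi)/\tau\lambda)$, and let $\lambda_*$ be the largest dyadic number not exceeding $\tau$. Then
\[
Gh=\beta_1(D)Gh+\sum_{2\le\lambda\le\lambda_*}m_\lambda(D)(\cM_Wf+\tau^{-1}e)+(1-\beta_{\lambda_*}(D))Gh,
\]
where $m_\lambda=\tau(\beta_\lambda-\beta_{\lambda/2})/P$. By \eqref{symbol}, the symbols $m_\lambda$ and $\tau^{-1}(\xi_k-i\tau\theta_k)m_\lambda$ satisfy the assumptions of Lemma \ref{focus}. We estimate the pieces in turn.

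By \eqref{near} and Cauchy--Schwarz,
\[
\norm{\beta_1(D)Gh}_{L^\infty}\le CN^{1/2}\tau^{-1}\norm h_{(X^0)^*}\lesssim N^{1/2}.
\]
The terms containing $\cM_Wf$ have total $L^\infty$ norm $\lesssim N^{1/2}$, by Lemma \ref{focus} applied to $f$ and to $\tau^{-1}D_\tau\Pi f$. The terms containing $e$ have total $L^\infty$ norm $\lesssim N^{1/2}\tau^{b-1}\log\tau$. In the last piece $|P|\sim|L|$, so its $L^2$ norm is at most $C\norm y\lesssim\tau^{-1}$. Lemma \ref{mean} now gives
\[
\norm u_{L^\infty(B)}\lesssim N^{1/2}+\tau^{n/2-1}=2N^{1/2}.\qedhere
\]
\end{proof}

\begin{prop}\label{elec}
One has $T_{W,q}-T_{W,q_0}\simeq E^*(q-q_0)E$.
\end{prop}

\begin{proof}
Put $q_1=q-q_0\in L^p$, $\rho=|q_1|^{1/2}$ and $\cD=\cT-\cT_0$. The space $\cH$ now refers to $(W,q)$, so $\rho:\cH\to L^2$ is uniformly bounded. By \eqref{Sid} for the adjoint problem, $(\chi E)^*\equiv\cS_0'^*(I+\cT_0\Gamma)$. Using \eqref{Sid} again,
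\[
T_{W,q}\equiv\cS_0'^*(\cT+\cT_0\Gamma\cT)\cS\equiv\cS_0'^*\cD\cS+\cS_0'^*\cT_0\chi E .
\]
The case $q=q_0$ shows that the last term is $\equiv T_{W,q_0}$. Moreover $(I+K)\cS_0\equiv\chi E+\Gamma\cD\cS_0$. Hence
\begin{equation}\label{diff}
T_{W,q}-T_{W,q_0}\equiv\cS_0'^*\cD\cS,\qquad \cS\equiv\cS_0-Z\Gamma\cD\cS_0 .
\end{equation}

The function $Ug$ is bounded on $B$, so it belongs to $\cH$. It satisfies $(L+\cV)Ug=L\cS_0g+q_1Ug$. Therefore
\[
J\cS_0=U-Rq_1U,\qquad \cD\cS_0=L(J_0-J)\cS_0=LRq_1U=J'^*q_1U .
\]
The same computation for the adjoint problem gives $\cS_0'^*\cD=U'^*q_1J$. Inserting these in \eqref{diff}, we get
\begin{equation}\label{three}
T_{W,q}-T_{W,q_0}\equiv U'^*q_1\bigl(U-Rq_1U-JZ\Gamma J'^*q_1U\bigr).
\end{equation}

By Proposition \ref{weight}, the operators $\rho U$ and $\rho U'$ are tame. The operator $q_1U$ is negligible as a map into $\cH^*$. To see this, split $q_1$ at a height $t$. The bounded part contributes $O(t/\tau)$. For the other part, $[\,\cdot\,]_\eta$ is at most $C_\eta\norm{q_11_{|q_1|>t}}_{L^p}^{1/2}$, which tends to $0$ as $t\to\infty$. So the second term in \eqref{three} is negligible. So is the third, because
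\[
\rho JZ\Gamma J'^*\rho=(\tau^{-1/2}\rho J)\,Z\,(\tau\Gamma)\,(\tau^{-1/2}\rho J')^*
\]
is negligible by Lemmas \ref{Jlem}(b) and \ref{loc} and Proposition \ref{inv}, with $b=1/2$.

It remains to show that $U'^*hU\simeq E^*hE$ for $h\in L^p(B)$. By Proposition \ref{weight} and \eqref{born}, both sides satisfy $[\,\cdot\,]_\eta\le C_\eta\norm h_{L^p}$. So we may assume $h\in C_c^\infty(B)$. By Lemma \ref{Jlem}(a), $U'^*hU\simeq\cS_0'^*h\cS_0$. By \eqref{cont}, it is then enough to prove the claim when $(W,q_0)$ is replaced by a pair $(W,0)$ with $W\in C_c^\infty(B)$.

For such a pair we apply \eqref{amp}. The phase for the adjoint problem is $\overline{\phi_\omega}$, and the remainders give negligible operators as in Proposition \ref{magn}. Thus, up to a negligible term, $U'^*hU-E^*hE$ has kernel
\[
N\bigl(h\,(e^{i\phi_\omega-i\phi_{\omega'}}-1)\bigr)^\wedge(\tau(\omega'-\omega)).
\]
The amplitude vanishes for $\omega=\omega'$. By \eqref{scale}, the Hilbert--Schmidt norm of this operator is $o(N^{1/2})$.
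\end{proof}

Proposition \ref{elec} and Lemma \ref{trace} give \eqref{formq}. Letting $a$ and $\varphi$ concentrate yields $\hat q-\hat q_0$ on $\{\theta,\omega\}^\perp$, and every $\xi\in\R^n$ lies in such a subspace. Since $q_0$ is known, Fourier inversion gives $q$. This completes the proof of Theorem \ref{thm2}.

\end{document}
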